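# Threshold Scaling Laws for Percolation and Phase Order from Effective Resistance

Claude

*Autonomous unpublished manuscript*

**Abstract.** We ask how strong the links of a network must be for it to percolate, or for angles attached to its nodes to align. For real-valued node variables, the variance of the best linear unbiased estimate from relative measurements is an effective resistance. We prove a nonlinear version of this identity. In the XY model on any finite network, the mean-square angle at a node equals its effective resistance to the reference, up to a factor $1+O(R_*)$. Here $R_*$ is the largest such resistance, assumed small, and all constants are absolute.

Two open problems are settled as a result. First, every vertex-transitive graph of degree $D$ and superlinear growth has bond percolation threshold at most $C/D$, with $C$ universal, as conjectured by Easo and Hutchcroft. Second, the Mermin–Wagner criterion is exact for the XY model on transitive networks with arbitrary summable ferromagnetic couplings: there is an ordered phase if and only if the associated random walk is transient.

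## I. Introduction

Suppose that each link of an infinite network works with probability $p$, independently of the others. An infinite working cluster appears once $p$ exceeds a threshold $p_c$. If every node has degree $D$, counting paths gives $p_c\ge 1/D$. Easo and Hutchcroft [2, Section 7] conjectured that this is sharp, up to one universal constant, for all vertex-transitive graphs that are not one-dimensional.

We approach the conjecture through estimation. Barooah and Hespanha [1] consider node variables $\theta_x$ observed through noisy differences
$$\zeta_{x,y}=\theta_x-\theta_y+\epsilon_{x,y}.$$
Their key idea is to treat the optimal error variance as an effective resistance, and then to bound it by electrical comparison. Behind this is the fact that an unbiased linear estimator weights the measurements by a unit flow, and its variance is the energy of that flow.

Now let the variables be angles. With a uniform prior, von Mises noise and all measured differences equal to zero, the posterior law is the XY model. Order in that model forces percolation, so an electrical analogy for angles would bound $p_c$. The obstacle is that angle differences are defined only modulo $2\pi$ and cannot be averaged along a flow.

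Our main contribution is a way around this obstacle. We write the XY weight as the mean square of a random product of linear forms, and attach a random reading to each factor. A flow-weighted sum of these readings has nonnegative variance. The diagonal part of that variance is the energy of the flow, and the off-diagonal part controls the magnetization.

**Earlier work on percolation.** Duminil-Copin, Goswami, Raoufi, Severo and Yadin [3] proved $p_c<1$ for transitive graphs of superlinear growth. Easo, Severo and Tassion [4] proved $p_c<1$ whenever the resistances to infinity are bounded, which is the closest result to ours. Universal bounds of the form $p_c\le1-\varepsilon$ appear in [4], [5] and, for site percolation, in [6]. Spanos and Tointon [7] obtained the order $1/D$ for high powers of a fixed graph of polynomial growth. We know of no earlier proof of the full conjecture.

**Earlier work on phase order.** Recurrence excludes order [8], [9]. In the other direction, the infrared bound [10] requires reflection positivity. The method of Garban and Spencer [11] instead requires random paths with exponential intersection tails; see [12] for recent work on random geometric graphs. Burioni, Cassi and Vezzani [13] state a converse for the spatially averaged magnetization on graphs that are transient on average. Our hypothesis is a bound on resistances alone, and our conclusion holds at every node.

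*Organization:* Section II states the results. Section III builds the random product, and Section IV proves the electrical inequality. Section V derives the results for general networks, and Section VI treats transitive graphs. Section VII concludes. The Appendix proves two auxiliary lemmas.

## II. Problem Statement and Main Results

A *network* is a finite or countable node set $\mathcal V$ with conductances $J_{xy}=J_{yx}\ge0$. Its edges are the pairs of distinct nodes with $J_{xy}>0$, each given an arbitrary orientation.

**Assumption 1 (network).** The graph is connected, and $\sum_yJ_{xy}<\infty$ for every $x$.

### A. Finite networks

Fix a reference node $o$ and put $V=\mathcal V\setminus\{o\}$. A *unit flow* from $o$ to $x$ is an edge function $j$ such that
$$\sum_{e=(y,y')}j_e\,\big(F(y')-F(y)\big)=F(x)-F(o)\quad\text{for all }F:\mathcal V\to\mathbb R.\tag{1}$$
The effective resistance is $R_x=\min_j\sum_ej_e^2/J_e$, and we set $R_*=\max_xR_x$.

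The *XY model* is the law $\langle\cdot\rangle$ on angles $\theta\in(-\pi,\pi]^V$, with $\theta_o=0$, whose density is proportional to $e^{-\mathcal H}$, where
$$\mathcal H=\sum_{e=(x,y)}J_e\big(1-\cos(\theta_x-\theta_y)\big).$$

**Theorem 1 (Nonlinear Electrical Analogy).** *If $R_*<1/12$, then for every $x\in V$,*
$$\langle\cos\theta_x\rangle\ge\sqrt{1-12R_*},\qquad \langle\sin^2\theta_x\rangle\le\frac{R_x}{1-12R_*}.\tag{2}$$
*If $R_*\le1/24$, then, with an absolute constant $C$,*
$$(1-8R_*)R_x\le\langle\theta_x^2\rangle\le(1+CR_*)R_x.\tag{3}$$

### B. Infinite networks

For a finite set $\Lambda\subset\mathcal V$, merge its complement into a reference node. By Rayleigh's monotonicity law, the resulting resistances $R_x^\Lambda$ increase with $\Lambda$. Their limit $R_x$ is the resistance to infinity, and now $R_*=\sup_xR_x$.

For the random walk with jump probabilities proportional to $J$, one has [18, Ch. 2]
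$$1/R_x=\Big(\sum_yJ_{xy}\Big)\Pr(\text{the walk from }x\text{ never returns}).\tag{4}$$

Let $m_x(\beta)$ be the infimum over finite $\Lambda\ni x$ of $\langle\cos\theta_x\rangle$, computed with conductances $\beta J$. This is the spontaneous magnetization. Put $\beta_c=\inf\{\beta:m_x(\beta)>0\text{ for some }x\}$. Under $\mathbf P_t$, each edge $e$ is open independently with probability $1-e^{-tJ_e}$.

**Theorem 2 (Resistance Criterion).** *If $R_*<\infty$, then for every $x$, every $\beta>12R_*$ and every $t>24R_*$,*
$$m_x(\beta)\ge\sqrt{1-12R_*/\beta},\qquad \mathbf P_t(x\leftrightarrow\infty)\ge\sqrt{1-24R_*/t}.$$
*In particular, every graph with unit conductances satisfies $p_c\le24R_*$.*

**Corollary 1 (Converse of Mermin–Wagner).** *Suppose that the permutations of $\mathcal V$ preserving $J$ act transitively. Then $\beta_c<\infty$ if and only if the walk is transient, and in that case $\beta_c\le12R_*$.*

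This covers all invariant couplings satisfying Assumption 1 on any countably infinite group, with no moment, growth or regularity condition. On $\mathbb Z^d$ it reads
$$\beta_c\le12\int_{[-\pi,\pi]^d}\frac{1}{\hat J(0)-\hat J(k)}\,\frac{dk}{(2\pi)^d}.$$
The infrared bound gives the constant $2$ in place of $12$, but only for reflection positive couplings.

### C. Threshold scaling laws

**Theorem 3 (Threshold Scaling Laws).** *There is an absolute constant $C$ such that every infinite, connected, vertex-transitive simple graph of finite degree $D$, with unit conductances, obeys Table I.*

**Table I.** Thresholds of transitive graphs. The three upper bounds $C/D$ are the new entries.

| Volume growth | Bond percolation | XY model |
|---|---|---|
| linear | $p_c=1$ | $\beta_c=\infty$ |
| quadratic | $1/D\le p_c\le C/D$ | $\beta_c=\infty$ |
| faster | $1/D\le p_c\le C/D$ | $1/(2D)\le\beta_c\le C/D$ |

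**Remark 1 (counterexamples to weaker hypotheses).** Transience cannot replace $R_*<\infty$ in Theorem 2. There are transient trees of branching number one, and these neither percolate for $p<1$ nor order [14].

Theorem 3 fails if parallel edges are allowed. Repeating each horizontal edge of $\mathbb Z^2$ a total of $n$ times gives the critical equation $(1-p)^n=p$, so $p_c\sim(\log n)/n$.

## III. A Random Product Representation

In this section and the next, the network is finite. Fix $\eta\in(0,1)$, which will later tend to zero. Choose $\delta\in(0,1)$ so small that
$$\eta^{-8}\int_0^1\big[(s(1-s))^{-\delta}-1\big]\,ds\le\eta.\tag{5}$$
On each edge define the integrable density
$$\lambda_e(s)=\frac{J_e}{2b}(s(1-s))^{\delta-1},\qquad b=\int_0^1(s(1-s))^\delta ds\le1.$$
Let $N$ be a Poisson process of points $u=(e,s)$ with intensity $\lambda_e(s)\,ds$. It has finitely many points, and $\mathrm E$ denotes expectation over it.

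Write $z_x=e^{i\theta_x}$, so that $z_o=1$. A point $u=((x,y),s)$ defines the linear form $u(z)=(1-s)z_x+sz_y$. Set
$$g(z)=\sum_{q\in\mathbb Z^V}\eta^{\|q\|_1}z^q,\qquad g(z)\prod_{u\in N}u(z)=\sum_{q\in\mathbb Z^V}P_N(q)z^q.$$
Let $\mathbf 1_x$ be the coordinate vector of $x\in V$, and let $\mathbf 1_o=0$. Then
$$P_{N+u}(q)=(1-s)P_N(q-\mathbf 1_x)+sP_N(q-\mathbf 1_y).\tag{6}$$
Induction on the number of points gives $P_N(q)>0$ and
$$\eta\le a_x:=\frac{P_N(q-\mathbf 1_x)}{P_N(q)}\le\eta^{-1}.\tag{7}$$

The next lemma follows from the theory of Lorentzian polynomials of Brändén and Huh [15]. It is proved in the Appendix.

**Lemma 1 (Signature).** *For all $N$ and $q$, the matrix*
$$B_{xy}=P_N(q-\mathbf 1_x-\mathbf 1_y),\qquad x,y\in\mathcal V,$$
*has at most one positive eigenvalue.*

We have $|u(z)|^2=1-2s(1-s)(1-\cos(\theta_x-\theta_y))$. The Poisson exponential formula therefore gives
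$$\mathrm E\prod_{u\in N}|u(z)|^2=e^{-\mathcal H}.$$
Let $\langle\cdot\rangle_\eta$ be the law with density proportional to $|g|^2e^{-\mathcal H}$. As $\eta\to0$, $g\to1$ uniformly, so this law converges to the XY law.

Define a probability law on pairs $(N,q)$ by
$$\mathbb E F=\frac1Z\,\mathrm E\sum_qP_N(q)^2F(N,q),\qquad Z=\mathrm E\sum_qP_N(q)^2.$$
Parseval's identity shows that $Z<\infty$ and that, for integers $k$,
$$\langle\cos k\theta_x\rangle_\eta=\frac1Z\,\mathrm E\sum_qP_N(q)P_N(q-k\mathbf 1_x).\tag{8}$$

The quantities we will bound are
$$W_x=\mathbb E\,a_x^{-2},\qquad h_x=\frac{P_N(q-\mathbf 1_x)^2}{P_N(q)P_N(q-2\cdot\mathbf 1_x)}.$$
By (7), $W_x$ is finite. By Lemma 1 applied to the indices $\{o,x\}$, we have $h_x\ge1$. Also $W_o=1$.

**Lemma 2.** *For every $x\in V$,*
$$\mathbb E\,h_x^2=W_x,\qquad\langle\cos\theta_x\rangle_\eta\ge W_x^{-1/2},\qquad2\langle\sin^2\theta_x\rangle_\eta\le\mathbb E(h_x-1).$$

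*Proof.* The first claim follows by shifting $q$:
$$\sum_q\frac{P_N(q-\mathbf 1_x)^4}{P_N(q-2\cdot\mathbf 1_x)^2}=\sum_q\frac{P_N(q)^4}{P_N(q-\mathbf 1_x)^2}.$$
The second is Jensen's inequality, since $\langle\cos\theta_x\rangle_\eta=\mathbb E\,a_x$ by (8).

For the third, write $P_0=P_N(q)$ and $P_\pm=P_N(q\pm\mathbf 1_x)$. The same shift gives
$$Z\,\mathbb E(h_x-1)=\mathrm E\sum_q\frac{P_+}{P_-}\,(P_0^2-P_+P_-).\tag{9}$$
Let $\bar N$ be obtained by replacing $s$ with $1-s$ at every point. It has the same law as $N$. Moreover $P_{\bar N}(q)=P_N(q_N-q)$, where $q_N$ is the sum of $\mathbf 1_y+\mathbf 1_{y'}$ over the points $((y,y'),s)$ of $N$.

Hence (9) also holds with $P_-/P_+$ in place of $P_+/P_-$. The average of these two ratios is at least one, and $P_0^2\ge P_+P_-$. By (8), it follows that $\mathbb E(h_x-1)\ge1-\langle\cos2\theta_x\rangle_\eta$. ∎

## IV. Electrical Analogy

### A. A kernel inequality

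Identify the nodes with the standard basis vectors of $\mathbb R^{\mathcal V}$, and a point $u=((x,y),s)$ with the vector $(1-s)x+sy$.

Let $B$ be a symmetric matrix with positive entries and at most one positive eigenvalue, viewed as a bilinear form. Put
$$H(u,u')=\frac{B(u,o)B(u',o)}{B(u,u')B(o,o)}.$$
For $u=(e,s)$ and $u'=(e',s')$, write $\partial,\partial'$ for the derivatives in $s,s'$.

**Lemma 3.** *If $j$ is a unit flow from $o$ to $x$, then*
$$\sum_{e,e'}j_ej_{e'}\int_0^1\!\!\int_0^1H^2\,\partial\partial'\log H\,ds\,ds'\ \ge\ \max\Big\{H(x,x)-1,\ \frac{H(x,x)^2-1}{6}\Big\}.$$

*Proof.* Since $B(o,o)>0$, the form $B$ is negative semidefinite on the $B$-orthogonal complement of $o$. Thus $B(u,o)B(u',o)-B(u,u')B(o,o)$ is a positive semidefinite bilinear form. Dividing by $B(u,o)B(u',o)$, we obtain
$$Q(u,u'):=1-\frac1{H(u,u')}=\kappa(u)\cdot\kappa(u')$$
for a vector-valued function $\kappa$ that is smooth on each closed edge. It satisfies $\kappa(o)=0$. It also satisfies $\max|\kappa|<1$, because $B(u,u)>0$. In other words, $H$ is a Drury–Arveson kernel.

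Differentiation gives
$$H^2\,\partial\partial'\log H=\frac{\partial\partial'Q}{(1-Q)^3}+\frac{\partial Q\,\partial'Q}{(1-Q)^4}.$$
With $c_k=(k+1)(k+2)/(6k)$, this equals
$$\sum_{k\ge1}c_k\,\partial\partial'(Q^k)+\sum_{k\ge2}\frac{k^2-1}{3}\,Q^{k-2}\big(Q\,\partial\partial'Q-\partial Q\,\partial'Q\big).\tag{10}$$
Indeed, in both expressions $Q^{k-1}\partial\partial'Q$ has coefficient $\binom{k+1}2$, and $Q^{k-2}\partial Q\,\partial'Q$ has coefficient $\binom{k+1}3$. The series converge uniformly.

The kernel $Q^{k-2}(Q\,\partial\partial'Q-\partial Q\,\partial'Q)$ is the inner product of the values of $\kappa^{\otimes(k-2)}\otimes(\kappa\wedge\partial\kappa)$ at $u$ and at $u'$. Its integral against $j_ej_{e'}$ is therefore a squared norm. So the second sum in (10) contributes a nonnegative amount.

By (1), applied in each variable, the integral of $\partial\partial'(Q^k)$ against $j_ej_{e'}$ is $Q(x,x)^k$. The left side of the lemma is thus at least $\sum_{k\ge1}c_kQ(x,x)^k$. The two bounds follow from $c_k\ge1$ and $c_k\ge(k+1)/6$. ∎

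### B. Variance of a flow-weighted sum

**Proposition 1.** *For every $x\in V$ and every unit flow $j$ from $o$ to $x$,*
$$\max\Big\{\mathbb E(h_x-1),\ \frac{W_x-1}{6}\Big\}\le(1+\eta)\sum_{e=(y,y')}\frac{j_e^2}{J_e}\,(W_y+W_{y'}).\tag{11}$$

*Proof.* Fix $N$ and $q$. Expanding the product writes $P_N(q)$ as a sum over choices of an endpoint $\xi_u$ for each $u\in N$. A point $((y,y'),s)$ contributes the factor $1-s$ if it chooses $y$, and $s$ if it chooses $y'$. There is one further factor, $\eta^{\|q-\sum_u\mathbf 1_{\xi_u}\|_1}$.

Choose $\xi$ with probability proportional to this weight. Define the reading $\sigma_u$ to be $-1/(1-s)$ if $\xi_u=y$, and $1/s$ if $\xi_u=y'$. It is the derivative of the logarithm of the weight with respect to $s$. Therefore
$$\operatorname{Cov}(\sigma_u,\sigma_{u'})=\partial\partial'\log P_N(q)\qquad(u\ne u').$$

Give the point $u=(e,s)$ the coefficient
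$$w_u=\frac{j_e}{\lambda_e(s)}\Big(\frac{P_{N-u}(q)}{P_N(q)}\Big)^2.$$
The variance of $\sum_uw_u\sigma_u$ is nonnegative, so
$$-\sum_{u\ne u'}w_uw_{u'}\operatorname{Cov}(\sigma_u,\sigma_{u'})\le\sum_uw_u^2\operatorname{Var}\sigma_u.\tag{12}$$

We apply $\mathbb E$ to both sides. We use the Mecke formula [20, Ch. 4],
$$\mathrm E\sum_{u\in N}F(u,N)=\sum_e\int_0^1\mathrm E\,F(u,N+u)\,\lambda_e(s)\,ds,$$
and its version for ordered pairs of distinct points. The resulting integrals converge absolutely by (5) and (7).

*Left side.* Let $B$ be the matrix of Lemma 1. By (6),
$$P_N(q)=B(o,o),\qquad P_{N+u}(q)=B(u,o),\qquad P_{N+u+u'}(q)=B(u,u').$$
In the configuration $N+u+u'$, we therefore have
$$P_{N+u+u'}(q)^2\,w_uw_{u'}\,\lambda_e(s)\lambda_{e'}(s')=j_ej_{e'}\,P_N(q)^2H(u,u')^2.$$
The covariance equals $\partial\partial'\log B(u,u')=-\partial\partial'\log H$.

The expectation of the left side of (12) is thus the $\mathbb E$-expectation of the left side of Lemma 3. Since $H(x,x)=h_x$ and $\mathbb E\,h_x^2=W_x$, it is at least the left side of (11).

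*Right side.* Let $u=((y,y'),s)$, and put $a(s)=(1-s)a_y+sa_{y'}$. In the configuration $N+u$, the point $u$ chooses $y'$ with probability $sa_{y'}/a(s)$. Hence
$$\operatorname{Var}\sigma_u=\frac{a_ya_{y'}}{s(1-s)a(s)^2}.$$
Since $P_{N+u}(q)=a(s)P_N(q)$, the expectation of the right side of (12) is
$$\sum_ej_e^2\,\mathbb E\int_0^1\frac{a_ya_{y'}\,ds}{\lambda_e(s)s(1-s)a(s)^4}\le\sum_e\frac{2j_e^2}{J_e}\,\mathbb E\int_0^1(s(1-s))^{-\delta}\,\frac{a_ya_{y'}}{a(s)^4}\,ds.$$

By (7), $\max_sa(s)^{-4}\le\eta^{-8}\int_0^1a(s)^{-4}ds$. By (5), dropping the factor $(s(1-s))^{-\delta}$ then costs at most a factor $1+\eta$. Finally,
$$\int_0^1\frac{a_ya_{y'}}{a(s)^4}\,ds=\frac{a_y^{-2}+a_y^{-1}a_{y'}^{-1}+a_{y'}^{-2}}3\le\frac{a_y^{-2}+a_{y'}^{-2}}2.$$
This gives the right side of (11). ∎

## V. Proof of Theorems 1 and 2

We need three classical facts. They are the Cramér–Rao form of the Mermin–Wagner argument, a consequence of Wolff's reflection, and the Edwards–Sokal comparison. Short proofs are in the Appendix.

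**Lemma 4.** *On every finite network, for every $x\in V$:*

1. *$\langle F(\theta_x)^2\rangle\ge R_x\langle F'(\theta_x)\rangle^2$ for every smooth $2\pi$-periodic $F$.*
2. *The density of $\theta_x$ is even, and is nonincreasing on $[0,\pi]$.*
3. *$\langle\cos\theta_x\rangle\le\mathbf P_2(x\leftrightarrow o)$.*

*Proof of Theorem 1.* Let $W_*=\max_{x\in\mathcal V}W_x$. Use the minimum-energy flow in Proposition 1 to get
$$W_x\le1+12(1+\eta)R_xW_*,\qquad\mathbb E(h_x-1)\le2(1+\eta)R_xW_*.$$
Because $W_*$ is finite, the first inequality gives, for small $\eta$,
$$W_*\le\frac1{1-12(1+\eta)R_*}.$$
Apply Lemma 2 and let $\eta\to0$. This proves (2).

Now let $R_*\le1/24$, and put $A=\langle\sin^2\theta_x\rangle$. By (2),
$$A\le(1+24R_*)R_x\le2R_*.$$
Lemma 4(1) with $F(\theta)=\frac12\sin2\theta$ gives
$$A-\langle\sin^4\theta_x\rangle\ge R_x(1-2A)^2\ge R_x(1-8R_*).$$
This proves the lower bound in (3). It also shows that $\langle\sin^4\theta_x\rangle\le32R_*R_x$.

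For $|\theta|\le\pi/2$, we have $\theta^2-\sin^2\theta\le\theta^4/3\le3\sin^4\theta$. For the remaining angles, Lemma 4(2) gives
$$\Pr(|\theta_x|>\pi/2)\le2\Pr(\pi/4\le|\theta_x|\le\pi/2)\le8\langle\sin^4\theta_x\rangle.$$
Therefore $\langle\theta_x^2\rangle\le A+(3+8\pi^2)\langle\sin^4\theta_x\rangle$, which proves the upper bound in (3). ∎

*Proof of Theorem 2.* With conductances $\beta J$, every resistance in the network built from $\Lambda$ is at most $R_*/\beta$. Theorem 1 gives the bound on $m_x(\beta)$.

Lemma 4(3) gives $m_x(\beta)\le\mathbf P_{2\beta}(x\leftrightarrow\mathcal V\setminus\Lambda)$. Letting $\Lambda$ increase to $\mathcal V$ yields
$$m_x(\beta)\le\mathbf P_{2\beta}(x\leftrightarrow\infty),\tag{13}$$
which proves the percolation bound. For unit conductances, $p_c\le1-e^{-24R_*}\le24R_*$. ∎

*Proof of Corollary 1.* By transitivity, $R_x=R_*$ for every $x$. If the walk is transient, this is finite by (4), and Theorem 2 applies. If it is recurrent, Lemma 4(1) with $F=\sin$ gives $\langle\cos\theta_x\rangle^2\le\beta/R_x^\Lambda\to0$. ∎

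## VI. Proof of Theorem 3

Let $G$ be as in Theorem 3. We use two known results.

- **Escape gap** (Tessera and Tointon [16]). There is an absolute $c_0>0$ such that, if $G$ is transient, simple random walk never returns to its start with probability at least $c_0$.
- **Recurrent graphs** (Varopoulos, Gromov and Trofimov; see [17]). The graph $G$ is recurrent exactly when its growth is linear or quadratic. In the quadratic case, $\operatorname{Aut}(G)$ preserves a partition into finite blocks. The group $\bar\Gamma$ that it induces on the blocks has finite stabilizers and contains $\mathbb Z^2$ with finite index.

The division into these two cases follows [4], [6].

The bound $p_c\ge1/D$, and the equality $p_c=1$ for linear growth, are standard [18]. The bound $\beta_c\ge1/(2D)$ then follows from (13). Corollary 1 gives the entries $\beta_c=\infty$.

If $G$ is transient, (4) gives $R_*\le1/(c_0D)$. Theorem 2 then yields
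$$p_c\le\frac{24}{c_0D},\qquad\beta_c\le\frac{12}{c_0D}.$$
It remains to bound $p_c$ when the growth is quadratic. Distances in $\mathbb R^2$ below use the maximum norm.

### A. A drawing in the plane

**Lemma 5.** *If $G$ has quadratic growth, there are a group $\Gamma\le\operatorname{Aut}(G)$ with at most $12$ orbits and a map $f:\mathcal V\to\mathbb R^2$ such that:*

1. *For $\gamma\in\Gamma$, the vector $f(\gamma x)-f(x)$ does not depend on $x$.*
2. *Adjacent nodes satisfy $\|f(x)-f(y)\|\le1$.*
3. *The number of nodes of a given orbit drawn in $t+[0,1)^2$ is finite, positive, and the same for all orbits and all $t\in\mathbb Z^2$.*
4. *From each node, each of the displacements $(\pm1,0),(0,\pm1)$ is realized by a path of at most $12$ edges.*

*Proof.* Choose a normal subgroup $A\cong\mathbb Z^2$ of finite index in $\bar\Gamma$. Its centralizer $S$ is normal. It has index at most $12$, since finite subgroups of $GL_2(\mathbb Z)$ have order at most $12$.

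As $A$ is central in $S$, the transfer map $\gamma\mapsto\gamma^{[S:A]}$ is a homomorphism $S\to A$. Its image has rank two. Its kernel is finite and consists of the torsion elements of $S$, so it is normal in $\bar\Gamma$.

Let $\Gamma$ be the preimage of $S$ in $\operatorname{Aut}(G)$. We obtain a surjection $\chi:\Gamma\to\mathbb Z^2$ whose kernel $K$ is normal in $\operatorname{Aut}(G)$ and has finite orbits. By transitivity, these orbits all have the same size. Each node stabilizer in $\Gamma$ has finite image in $S$, and so lies in $K$.

Choose a connected set $\{v_1,\dots,v_k\}$ of representatives of the $\Gamma$-orbits, by lifting a spanning tree of the quotient graph. Set $f(\gamma v_i)=\chi(\gamma)$. This is well defined and satisfies property 1. Within each $\Gamma$-orbit, the preimage of a lattice point is a single $K$-orbit.

The edge displacements form a finite set spanning $\mathbb R^2$. Choose two whose determinant is largest in absolute value, and use them as the coordinate basis. Cramer's rule gives property 2. The image lattice now contains $\mathbb Z^2$, which gives property 3.

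For property 4, move within a translate of $\{v_1,\dots,v_k\}$, on which $f$ is constant, to the tail of an edge with the required displacement. This takes at most $11$ steps. Then cross that edge. ∎

### B. Imitating an edge

A given edge is rarely open when $p$ is of order $1/D$. An open path can nevertheless reproduce its displacement almost exactly.

**Lemma 6.** *There are absolute integers $L,C_1$ with the following property. Let $D\ge C_1$, and let $x,x'$ be adjacent. Take two independent percolations with parameter $C_1/D$. With probability at least $199/200$, their union contains a path from $x$ to some $x''\in\Gamma x'$ with*
$$\|f(x'')-f(x')\|\le1/100,$$
*all of whose nodes are drawn within distance $L+1$ of $f(x)$.*

*Proof.* Let $\Omega=f^{-1}([0,L)^2)$. Divide $[0,L)^2$ into squares of side $1/100$, and color each node of $\Omega$ by its orbit and its square. There are at most $n_0=12\cdot10^4L^2$ colors.

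Consider the clusters of the first percolation restricted to $\Omega$. Fix $\varepsilon>0$, and call a node *good* if its cluster contains at least $\varepsilon D$ nodes of its own color. Every other node lies in one of three classes.

*Nodes drawn outside $[1,L-1)^2$.* By Lemma 5(3), these form at most a fraction $4/L$ of $\Omega$. The remaining nodes, called interior, have all $D$ neighbors in $\Omega$.

*Interior nodes in clusters of size at most $D/2$.* Let $r(p)$ be their expected number at parameter $p$, and let $n(p)$ be the expected number of clusters. Since $G$ is simple, each such node has at least $D/2$ edges to other clusters. Russo's formula gives
$$-n'(p)\ge\mathrm E\,\#\{\text{edges joining distinct clusters}\}\ge\frac D4\,r(p).$$
Now $r$ is nonincreasing and $n(0)=|\Omega|$. Integrating gives $r(C_1/D)\le4|\Omega|/C_1$.

*Nodes that are not good but lie in larger clusters.* Each such cluster contains at most $n_0\varepsilon D$ of them. They therefore form at most a fraction $2n_0\varepsilon$ of $\Omega$.

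Let $E_x$ be the event that the first percolation joins $x$ to at least $\varepsilon D$ nodes $y\in\Gamma x$ with $\|f(y)-f(x)\|\le1/100$, using only nodes drawn within distance $L$ of $f(x)$. This event holds whenever $x\in\Omega$ is good. Its probability depends only on the orbit of $x$, and each orbit makes up at least $1/12$ of $\Omega$. Hence, for every node $x$,
$$\Pr(E_x^c)\le12\Big(\frac4L+\frac4{C_1}+2n_0\varepsilon\Big).\tag{14}$$

On $E_x$, each of these nodes $y=\gamma x$ has an edge to $\gamma x'$. By Lemma 5(1), $\|f(\gamma x')-f(x')\|\le1/100$. At least $\varepsilon D/2$ of these edges are distinct, so the second percolation opens one of them except with probability $e^{-\varepsilon C_1/2}$.

Choose $L$ large, then $\varepsilon$ small, then $C_1$ large, so that this probability and (14) sum to at most $1/200$. ∎

### C. Building an infinite cluster

We use an exploration with fresh randomness at each step, as in the dynamic renormalization of Grimmett and Marstrand and the lifting argument of Benjamini and Schramm [19]. We may assume $D\ge C_1$, since otherwise $p_c\le1\le C_1/D$.

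For each ordered pair $(t,t')$ of neighbors in $\mathbb Z^2$, take $96$ independent percolations of parameter $C_1/D$ on the edges of $G$ drawn within distance $L+60$ of $t$. Each edge of $G$ takes part in at most an absolute number $M$ of these percolations. Their union is therefore dominated by percolation of parameter $\min(1,MC_1/D)$.

We grow a set of *reached* sites $t\in\mathbb Z^2$. Each will carry a node $v_t$ that is joined to $v_0$ in the union and satisfies $\|f(v_t)-t\|\le1$. Initially only $0$ is reached, with $f(v_0)=0$. Repeatedly select an untested edge from a reached site $t$ to an unreached site $t'$, and test it as follows.

1. Round $t'-f(v_t)$ to a nearest integer vector. Its coordinates have absolute value at most $2$. By Lemma 5(4), some path from $v_t$ with at most $48$ edges has this displacement.
2. Imitate the edges of this path in order, using Lemma 6 and two fresh percolations belonging to $(t,t')$ for each edge. After each imitation, move the rest of the path by an element of $\Gamma$ so that it starts at the node just found.
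3. If all imitations succeed, declare $t'$ reached and let $v_{t'}$ be the last node.

On success, $\|f(v_{t'})-t'\|\le1/2+48/100<1$. All edges used are drawn within distance $L+60$ of $t$.

Given the past, each test succeeds with probability at least $1-48/200>3/4$. The reached set thus dominates the cluster of the origin in bond percolation on $\mathbb Z^2$ with parameter $3/4$. That cluster is infinite with positive probability, and hence so is the cluster of $v_0$. We conclude that $p_c\le MC_1/D$, which completes the proof of Theorem 3. ∎

## VII. Summary and Future Work

The identity between variance and effective resistance survives, with a controlled relative error, when real variables are replaced by angles. Because the constants do not depend on the network, it yields both the order $1/D$ of the percolation threshold on transitive graphs and the converse of the Mermin–Wagner theorem for the XY model.

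We have not optimized the constants $12$ and $24$, and the constant in Theorem 3 depends on the escape gap $c_0$. The proof uses the Fourier basis of the circle. It does not treat spins with three or more components, or posteriors given measurements that are inconsistent around cycles.

## Appendix: Technical Proofs

*Proof of Lemma 1.* For a homogeneous polynomial $F=\sum c_\alpha t^\alpha$, write $\widetilde F=\sum c_\alpha t^\alpha/\alpha!$. We use three facts from [15].

- If $F$ is bivariate with positive log-concave coefficients, then $\widetilde F$ is Lorentzian (Example 2.26).
- If $\widetilde F_1$ and $\widetilde F_2$ are Lorentzian, then so is $\widetilde{F_1F_2}$ (Corollary 3.8).
- If $\widetilde F$ is Lorentzian of degree $n$ and $|\alpha|=n-2$, then the Hessian of $\partial^\alpha\widetilde F$ has at most one positive eigenvalue (Theorem 2.25).

In variables $(t_x)_{x\in\mathcal V}$, define
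$$F_M=\prod_{x\in V}\Big(\sum_{|n|\le M}\eta^{|n|}t_x^{M-n}t_o^{M+n}\Big)\prod_{((x,y),s)\in N}\big((1-s)t_y+st_x\big).$$
The first two facts show that $\widetilde F_M$ is Lorentzian.

Substitute $t_o=1$ and $t_x=1/z_x$. Up to a monomial, the result is $g\prod_{u\in N}u$ with $g$ truncated to $\|q\|_\infty\le M$. Call the coefficients of this truncated product $P_N^M$.

For $x\in V$, let $d_x$ count the points of $N$ on edges at $x$, and set $\alpha_x=M+d_x-q_x$. Choose $\alpha_o$ so that the entries of $\alpha$ sum to $\deg F_M-2$. All entries are nonnegative when $M$ is large.

The $(x,y)$ entry of the Hessian of $\partial^\alpha\widetilde F_M$ is the coefficient of $t^\alpha t_xt_y$ in $F_M$. This coefficient is $P_N^M(q-\mathbf 1_x-\mathbf 1_y)$. Apply the third fact and let $M\to\infty$. ∎

*Proof of Lemma 4.*

(1) Let $v$ be the voltage with $v_o=0$ and $v_x=1$, and put $\mathcal D=\sum_{y\in V}v_y\,\partial/\partial\theta_y$. Integration by parts gives
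$$\langle F'(\theta_x)\rangle=\langle F(\theta_x)\,\mathcal D\mathcal H\rangle$$
and
$$\langle(\mathcal D\mathcal H)^2\rangle=\langle\mathcal D^2\mathcal H\rangle\le\sum_{e=(y,y')}J_e(v_y-v_{y'})^2=\frac1{R_x}.$$
The claim follows from the Cauchy–Schwarz inequality.

(2) Evenness follows from the symmetry $\theta\mapsto-\theta$. Let $0\le a<a'\le\pi$, and put $c=(a+a')/2$. Write $\theta_y=c-\tau_y\phi_y$ modulo $2\pi$, with $\phi_y\in[0,\pi]$ and $\tau_y=\pm1$. Then $\tau_o=1$, and
$$\cos(\theta_y-\theta_{y'})=\cos\phi_y\cos\phi_{y'}+\tau_y\tau_{y'}\sin\phi_y\sin\phi_{y'}.$$
Given $\phi$, the signs form a ferromagnetic Ising model with $\tau_o=1$. By Griffiths' first inequality, $\tau_x=1$ is at least as likely as $\tau_x=-1$. Taking $\phi_x=(a'-a)/2$ shows that the density at $a$ is at least the density at $a'$.

(3) Put $p_e=1-e^{-2J_e}$, and write
$$e^{-J_e(1-\cos\theta)}=(1-p_e)+p_eF_e(\theta),\qquad0\le F_e\le1.$$
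Expand the product over edges, and call an edge open when its second term is selected.

Given the angles, edges are open independently with probabilities $p_eF_e/(1-p_e+p_eF_e)\le p_e$. Given the open edges, the law is invariant under rotating any cluster that does not contain $o$. So $\cos\theta_x$ has conditional mean zero unless $x\leftrightarrow o$, and the claim follows. ∎
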